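\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amscd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\BB}{\mathbf B}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Infinite products associated to coverings of $\mathbf P^1$]
{Infinite products associated to coverings of $\mathbf P^1$
for all weights of Deligne--Mostow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 32N15; Secondary 11F55, 14J15, 33C65}
\keywords{period map, automorphic form, complex ball, theta constant}

\begin{abstract}
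For every weight of Deligne--Mostow and Terada with at least five branch
points, arithmetic or not, we invert the period map by automorphic forms
written as infinite products over mirrors. All constants are determined.
We show that theta constants of the Prym variety cannot give the inverse
for every weight. For Mostow's half-integral weights, including twelve
points, we obtain the inverse from the derivatives of a single product.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge5$ rational numbers $\mu_1,\dots,\mu_n$ in $(0,1)$ with sum $2$.
Write $d$ for their least common denominator and put $N=n-3$.
The periods of $\omega=dt/w$ on the curve
$$
C:\ w^d=\prod_{j=1}^n(t-x_j)^{d\mu_j}
$$
define a multivalued map $p$ from the moduli space $M$ of $n$ ordered
distinct points of $\mathbf P^1$ to the unit ball $\BB\subset\CC^N$.
Let $\Gamma_\mu$ be its monodromy group. By \cite{DM} and \cite{Te},
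the inverse of $p$ is single valued if
\begin{equation}\label{INT}
m_{ij}:=(1-\mu_i-\mu_j)^{-1}\in\ZZ
\quad\text{whenever } i\ne j \text{ and } \mu_i+\mu_j<1 .
\end{equation}
The condition is also necessary, because near $x_i=x_j$ one coordinate of
$p$ behaves like $(x_j-x_i)^{1/m_{ij}}$. Up to order, $36$ weights satisfy
\eqref{INT}. For some of them, such as $(3,3,3,3,5,7)/12$, the lattice
$\Gamma_\mu$ is not arithmetic.

Matsumoto and Terasoma \cite{MT} asked for an expression of $p^{-1}$ by
explicit automorphic forms for these weights. They found one for
$\mu=(1/4)^8$, with $105$ forms built from theta constants of a Prym
variety. For this weight, the forms were later tabulated in \cite{MMN} and
obtained from Borcherds products in \cite{Kon}. The ring of forms was
described in \cite{FS}, and the constant in the Thomae type formula was
found by Nakano \cite{N}. Other weights are treated in \cite{S},
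\cite{Ma1}, \cite{Ma2}, \cite{Koi} and \cite{MN}. Each of these works
concerns one arithmetic weight and its confluences. In the non-arithmetic
cases the ball still maps to a Siegel space \cite{CW}, but that map is
itself constructed from $p^{-1}$. In this paper, we treat all $36$ weights
by one formula.

We first introduce the two sides of the formula. Let $R_k$ be the set of
symmetric matrices $r=(r_{ij})$ of non-negative integers with $r_{ii}=0$
and $\sum_jr_{ij}=k\mu_i$. For $r\in R_k$ put
$$
P_r(x)=\prod_{i<j}(x_j-x_i)^{r_{ij}},
$$
a polynomial of degree $k$. By Kempe's theorem (see \cite{HMSV}), the $P_r$
with $r\in R_d$ generate the ring of invariants for the weight $d\mu$.
Hence they define a projective embedding $P$ of $M$.

The collision $x_i=x_j$, for $\mu_i+\mu_j<1$, corresponds to a
$\Gamma_\mu$-orbit $\mathcal H_{ij}$ of hyperplanes of $\BB$, called
mirrors. For $H\in\mathcal H_{ij}$ put $r(H)=m_{ij}r_{ij}$. Let $a=a_H$ be
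the point of $H$ nearest to the origin. If $a\ne0$, we define
\begin{equation}\label{factor}
b_H(z)=b_a(z)=
\frac{E\Bigl(\dfrac{1-|a|^2}{1-(z,a)}\Bigr)}{E(1-|a|^2)},
\qquad
E(y)=(1-y)\exp\sum_{j=1}^{N-1}\frac{y^j}{j}.
\end{equation}
For the finitely many mirrors through the origin, $b_H$ is a linear form
(Definition \ref{linear}). The coordinates $z=p(x)$, a period $v_0(x)$, and
a constant $\kappa_0$ given by the beta function are specified in
Section \ref{period}.

\begin{theorem}[Main Theorem]\label{main}
Let $\mu$ be any weight satisfying \eqref{INT}. For every $r\in R_k$, the
product over the mirrors
\begin{equation}\label{product}
\TT_r(z)=\lim_{\rho\to1}\ \prod_{|a_H|<\rho}b_H(z)^{r(H)}
\end{equation}
converges locally uniformly on $\BB$ to an automorphic form of weight $k$
for $\Gamma_\mu$, and
\begin{equation}\label{thomae}
\TT_r(p(x))=\bigl(v_0(x)/\kappa_0\bigr)^kP_r(x).
\end{equation}
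In particular, for $\TT=(\TT_r)_{r\in R_d}$ we have $\TT\circ p=P$, and
$P^{-1}\circ\TT$ is the inverse of $p$.
\end{theorem}

For $\mu=(1/4)^8$, the set $R_4$ consists of the $105$ partitions into
pairs. We recover the main theorem of \cite{MT}, with products in place of
theta constants. One might hope to keep the theta constants, at least for
all arithmetic weights. This is impossible.

\begin{theorem}\label{notheta}
The weight $\mu=(5,5,5,6,3)/12$ satisfies \eqref{INT} and is arithmetic,
but no cross-ratio of the branch points, as a function on $\BB$, is
invariant under a congruence subgroup. Hence no cross-ratio is a quotient
of homogeneous polynomials of equal degree in the theta constants, with
rational characteristics, of a principally polarized abelian variety
isogenous to the polarized Prym variety of $C$.
\end{theorem}

Let $\mathfrak S_\mu$ be the group of permutations preserving $\mu$.
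Mostow \cite{Mo} showed that $M/\mathfrak S_\mu$ is uniformized by $p$
under the weaker condition
\begin{equation}\label{HINT}
m_{ij}\in\ZZ,\ \text{ or }\ \mu_i=\mu_j\text{ and }2m_{ij}\in\ZZ,
\qquad\text{whenever } i\ne j,\ \mu_i+\mu_j<1 .
\end{equation}
The largest example is $\mu=(1/6)^{12}$.

\begin{theorem}\label{half}
Assume \eqref{HINT}. There is a homogeneous function $\Delta$ on the cone
over $\BB$, given by a product \eqref{product}, with the following
properties.
\begin{enumerate}
\item Every rational function on $M/\mathfrak S_\mu$ is a rational function
of the partial derivatives of $\log\Delta$ of orders $1,\dots,2n-4$.
\item There are finitely many automorphic forms of one weight and
character, polynomial in $\Delta$ and its derivatives, whose composite with
$p$ is an injective morphism from $M/\mathfrak S_\mu$ to a projective space.
\end{enumerate}
\end{theorem}

Theorem \ref{half} is less explicit than Theorem \ref{main}. We express the
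derivatives of $\log\Delta$ in terms of $x$ by a closed recursion, but the
rational functions in (1) must then be found by elimination, and we give no
bound for the weight in (2).

We outline the proof of Theorem \ref{main}. The right hand side of
\eqref{thomae} is a holomorphic function on $\BB$ with a known divisor. We
apply a Poisson--Jensen formula to it on the sphere of radius $\rho$. The
zeros contribute the factors \eqref{factor}. The boundary integral
disappears on average as $\rho\to1$, because large spherical shells become
equidistributed in $\BB/\Gamma_\mu$. The remaining constant is found by
degenerating a polygon to a triangle. No arithmetic property of
$\Gamma_\mu$ is used. The convergence is conditional, so the order of the
factors is part of the statement.

In one variable, the factors \eqref{factor} are those of the canonical
products of Djrbashian \cite{Dj} and Tsuji \cite{Ts}, and Myrberg \cite{My}
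studied conditionally convergent products for Fuchsian functions. The
function $\log E(1-|a|^2)$ is the harmonic Green kernel of a hyperplane, so
\eqref{product} is a holomorphic counterpart of the Green functions of Oda
and Tsuzuki \cite{OT}. The polygon coordinates come from \cite{Th} and
\cite{BG}. For the field generated by the derivatives of a Siegel modular
form, see \cite{BZ}.

\begin{notation}
We write $\mathbf e(\alpha)=\exp(2\pi\sqrt{-1}\alpha)$ and
$(z,w)=\sum z_j\bar w_j$. The invariant probability measure on the unit
sphere is $\sigma$. For $a\in\BB\setminus\{0\}$ we put $\hat a=a/|a|$ and
$\delta_a=1-|a|^2$.
\end{notation}

\section{The period map of $C$}\label{period}

\subsection{Polygons and coordinates on the ball}

\begin{lemma}
The indices can be divided into three blocks, each of total weight less
than $1$.
\end{lemma}
\begin{proof}
Start with singletons and merge the two lightest parts repeatedly. All
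weights stay below $1$ until three parts are left, unless we reach four
parts of weight $1/2$. In that case one part has at least two elements.
Split it in two and add the pieces to two different parts.
\end{proof}

We renumber the indices so that the blocks are intervals, with weights
$\nu',\nu'',\nu'''$. Let $J$ be the set of the $N$ indices which are not
the first of their block. If the block of $j$ begins with $s$, we put
$\nu_j=\mu_s+\dots+\mu_j$.

For real $x_1<\dots<x_n$, the integral of $\omega$ maps the upper half
plane onto a convex polygon with exterior angles $\pi\mu_j$. Let $\ell_j$
be the length of the image of $[x_j,x_{j+1}]$ and $L_j$ the line containing
it; the line $L_0=L_n$ belongs to the interval through $\infty$. The three
lines belonging to intervals between different blocks bound a triangle
$T_0$. For $j\in J$ in the block beginning with $s$, let $T_j$ be the
triangle bounded by $L_{s-1},L_{j-1},L_j$. Its angles on $L_{j-1}$ are
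$\pi\nu_{j-1}$ and $\pi\mu_j$. The polygon is obtained from $T_0$ by
cutting off the $T_j$. We put
$$
v_j=\sqrt{\operatorname{area}(T_j)}\quad(j\in\{0\}\cup J),\qquad
z_j=v_j/v_0\quad(j\in J).
$$
By the law of sines, the $v_j$ and the $\ell_j$ are real linear
combinations of each other, with coefficients depending only on $\mu$. Thus
$v=(v_j)$ is a basis of the periods of $\omega$. It continues analytically
along all paths in the space of distinct points $x\in\CC^n$.

Half the area of the metric $|\omega|^2$ on $\mathbf P^1$ is the Hermitian
form $|v_0|^2-\sum_{j\in J}|v_j|^2$ (see \cite{Th}, \cite{BG}). So $v$ lies
in the cone $\mathcal C$ where this form is positive, and the monodromy of
$v$ is a subgroup $\tilde\Gamma_\mu$ of $U(1,N)$. The period map is
$p(x)=z$, and $\Gamma_\mu$ is the projective image of $\tilde\Gamma_\mu$.
A holomorphic function $F$ on $\BB$ is an automorphic form of weight $k$ if
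$v_0^{-k}F(z)$ is invariant under $\tilde\Gamma_\mu$.

A unimodular substitution
$x_j\mapsto(\alpha x_j+\beta)/(\gamma x_j+\delta)$ near the identity
multiplies $v$ by $\prod(\gamma x_j+\delta)^{\mu_j}$. Hence it leaves
$v_0^kP_r$ unchanged for $r\in R_k$.

\subsection{Mirrors}

Join $x_i$ and $x_j$ $(i<j)$ by an arc in the upper half plane. The full
twist about this arc acts on $v$ with eigenvalues
$1,\dots,1,\mathbf e(-\mu_i-\mu_j)$. If $\mu_i+\mu_j<1$, it is a complex
reflection in the hyperplane on which the integral along the arc vanishes:
$$
H_{ij}:\ \sum_{l=i}^{j-1}
\mathbf e\Bigl(\frac{\mu_1+\dots+\mu_l}{2}\Bigr)\ell_l=0 .
$$
We put $\mathcal H_{ij}=\Gamma_\mu H_{ij}$ in this case, and
$\mathcal H_{ij}=\emptyset$ otherwise.

These reflections and their complex conjugates generate $\Gamma_\mu$.
Indeed, the twists for all pairs generate $\pi_1(M)$. If
$\mu_i+\mu_j\ge1$, the twist for $\{i,j\}$ equals the full twist of the
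other points. This is a product of twists about arcs in the lower half
plane, joining pairs of weight less than $1$. Thus the mirrors are
determined from $\mu$ by linear algebra alone.

Let $\BB^\circ$ be the complement of the mirrors, and let
$\Gamma'_\mu\supset\Gamma_\mu$ be the monodromy group over
$M/\mathfrak S_\mu$. We use the following results of \cite{DM}, \cite{Mo}
and \cite[Theorem 0.2]{Th}.

\begin{theorem}[Deligne--Mostow, Mostow, Thurston]\label{DM}
Assume \eqref{HINT}.
\begin{enumerate}
\item The groups $\Gamma_\mu$ and $\Gamma'_\mu$ are lattices. The mirrors
are locally finite, and each has finite volume modulo its stabilizer.
\item The map $p$ is a covering from the universal cover $\tilde M$ of $M$
onto $\BB^\circ$. It induces
$M/\mathfrak S_\mu\simeq\BB^\circ/\Gamma'_\mu$, and under \eqref{INT} also
$M\simeq\BB^\circ/\Gamma_\mu$.
\item At a general point of $H\in\mathcal H_{ij}$, only $x_i$ and $x_j$
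collide. Fix three of the other points. Then $v$, $x_i+x_j$ and the $x_l$
$(l\ne i,j)$ are holomorphic in $z$ near this point, $v_0\neq0$, and
$(x_j-x_i)^{1/m_{ij}}$ is a local equation of $H$.
\end{enumerate}
\end{theorem}

In particular a mirror determines its pair $\{i,j\}$ under \eqref{INT}, and
determines it up to $\mathfrak S_\mu$ under \eqref{HINT}.

\subsection{Degeneration to a triangle}

With the beta function $B$, we put
$$
\kappa(\alpha,\beta)=B(1-\alpha,1-\beta)
\left|\frac{\sin\pi\alpha\,\sin\pi\beta}{2\sin\pi(\alpha+\beta)}\right|^{1/2},
\quad
\kappa_0=\kappa(\nu',\nu''),\quad
\kappa_j=\kappa(\nu_{j-1},\mu_j)\ \ (j\in J).
$$

\begin{definition}\label{linear}
For a mirror $H$ through the origin, $b_H$ is the linear form vanishing on
$H$ which has the shape
$(\kappa_0/\kappa_j)z_j+\sum_{l<j}c_lz_l$ for some $j\in J$.
\end{definition}

Let $y_1<y_2<y_3$ be the first points of the three blocks. For $j\in J$ in
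the block beginning with $s$, put $t_j=x_j-x_s$. We let the $t_j$ tend to
$0$ one after another, in increasing order of $j$. A function of $x$ is
called \emph{monic} if its quotient by some product of real powers of the
$t_j$ and of $y_2-y_1$, $y_3-y_1$, $y_3-y_2$ has iterated limit $1$.
Products and quotients of monic functions are monic. A monic constant
equals $1$, since all the exponents must then vanish.

\begin{lemma}\label{monic}
The functions $x_j-x_i$ $(i<j)$, $v_0/\kappa_0$ and $b_H(p(x))$ $(0\in H)$
are monic, and $p(x)$ tends to $0$.
\end{lemma}
\begin{proof}
The first case is clear. Let $j=s+1$ be the least element of $J$. As
$t_j\to0$, we have
$$
\ell_s\sim B(1-\mu_s,1-\mu_j)\,t_j^{1-\nu_j}
\prod_{l\ne s,j}|x_l-x_s|^{-\mu_l}.
$$
The triangle $T_j$ has the side $\ell_s$ with adjacent angles $\pi\mu_s$
and $\pi\mu_j$. Hence
$v_j/\kappa_j\sim t_j^{1-\nu_j}\prod_{l\ne s,j}|x_l-x_s|^{-\mu_l}$. By
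dominated convergence, the other triangles tend to those of the polygon in
which $x_s$ and $x_j$ are replaced by one point of weight $\nu_j<1$. We
repeat the argument for this polygon. It follows that each $v_j/\kappa_j$
$(j\in J)$ is monic, that $z_j\to0$, and that $z_l/z_j\to0$ for $l<j$.

At the end we reach the triangle $T_0$. Its side between the exterior
angles $\pi\nu'$ and $\pi\nu''$ has length
$$
B(1-\nu',1-\nu'')(y_2-y_1)^{\nu'''-1}(y_3-y_1)^{\nu''-1}(y_3-y_2)^{\nu'-1}.
$$
So $v_0/\kappa_0$ is monic. Therefore $(\kappa_0/\kappa_j)z_j$ is monic,
and so is $b_H$.
\end{proof}

\section{Products over hyperplanes}

In this section, $N\ge2$ and $\Gamma$ is an arbitrary lattice in $PU(1,N)$.
The invariant volume on $\BB$ is denoted by $\vol$.

\subsection{A Poisson--Jensen formula}

Put $K(z,\zeta)=(1-(z,\zeta))^{-N}-1$. The integral of $K(z,\cdot)$ over
each circle $\{\mathbf e(\theta)\zeta\}$ vanishes. Note that $b_a(0)=1$,
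and that the divisor of $b_a$ is the hyperplane $(z,a)=|a|^2$.

\begin{proposition}\label{PJ}
Let $F=\Lambda e^g\prod_a(1-(z,a)/|a|^2)$, where $\Lambda$ is a product of
non-zero linear forms, $g$ is holomorphic near $\overline\BB$ with
$g(0)=0$, and $a$ runs over a finite family in $\BB\setminus\{0\}$. Then
for $z\in\BB$,
$$
F(z)=\Lambda(z)\prod_ab_a(z)\cdot
\exp\int\log|F(\zeta)|^2K(z,\zeta)\,d\sigma(\zeta).
$$
\end{proposition}
\begin{proof}
We treat each factor separately. For $\Lambda$ the integral is zero, since
$|\Lambda|$ is constant on the circles above. For $e^g$ it is $g(z)$, by
Cauchy's formula for the ball.

For the other factors we may assume $a=(t,0,\dots,0)$ with $0<t<1$, and
$|z|<t$. Put $c=z_1/t$. By invariance under $U(N-1)$, we may replace
$K(z,\zeta)$ by $\sum_{j\ge1}\binom{N+j-1}{j}(z_1\bar\zeta_1)^j$. The mean
of $\bar\zeta_1^{\,j}\log|1-\zeta_1/t|^2$ over the argument of $\zeta_1$ is
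$-\min(|\zeta_1|^2,t^2)^j/(jt^j)$. Since
$\sigma\{|\zeta_1|^2>s\}=(1-s)^{N-1}$, the integral equals
$$
I=-\int_0^{t^2}\bigl((1-sc)^{-N}-1\bigr)(1-s)^{N-1}\frac{ds}{s}.
$$
Put $y=(1-s)/(1-sc)$. From $(\log E)'(y)=-y^{N-1}/(1-y)$ we get
$$
\frac{d}{ds}\log E(y)=\frac{(1-s)^{N-1}}{s(1-sc)^N}.
$$
So the integrand of $I$ is the logarithmic derivative of $E(y)/E(1-s)$.
This quotient tends to $1-c$ as $s\to0$, and equals $b_a(z)$ at $s=t^2$.
Therefore $1-c=b_a(z)e^I$.
\end{proof}

\subsection{Equidistribution and the boundary integral}

\begin{proposition}[{\cite[Theorems 1 and 2]{PP}}]\label{equi}
Let $Y$ be a point of $\BB$, or a hyperplane which has a locally finite
$\Gamma$-orbit and finite volume modulo its stabilizer. Let $a$ run over
the points nearest to $0$ on those members of $\Gamma Y$ which do not
contain $0$. There is $c>0$ such that, for every continuous function
$\varphi$ on the sphere,
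$$
\lim_{\eps\to0}\ \eps^N\sum_{\delta_a>\eps}\varphi(\hat a)
=c\int\varphi\,d\sigma .
$$
\end{proposition}

This is the counting and equidistribution of common perpendiculars from the
point $0$ to $Y$, applied to a torsion-free subgroup of finite index. The
hypotheses of \cite{PP} hold: the Bowen--Margulis measure is the Liouville
measure, which is finite and mixing, and the skinning measures are the
finite invariant measures on the unit normal bundles. For curvature in
$[-4,-1]$, the critical exponent is $2N$ and
$\delta_a=\cosh^{-2}\operatorname{dist}(0,a)$.

For the rest of this section, let $F\ne0$ be holomorphic on $\BB$, and
suppose that
$$
u(z)=\log\bigl(|F(z)|^2(1-|z|^2)^k\bigr)
$$
is $\Gamma$-invariant for some real $k$.

\begin{lemma}\label{L1}
The function $u$ is integrable on $\BB/\Gamma$.
\end{lemma}
\begin{proof}
It is locally integrable, so only the finitely many cusps matter \cite{GR}.
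At a cusp we use the Siegel domain $Y=\operatorname{Im}\tau-|w|^2>0$,
$w\in\CC^{N-1}$, on which the volume has density $Y^{-N-1}$. There
$u=\log(|G|^2Y^k)$ with $G$ holomorphic. After scaling, $\Gamma$ contains
$\tau\mapsto\tau+1$, and it contains Heisenberg translations covering
$w\mapsto w+\lambda$ for all $\lambda$ in a full lattice. A neighborhood of
the cusp is covered by a set
$\{|w|\le c,\ 0\le\operatorname{Re}\tau\le1,\ \operatorname{Im}\tau\ge c'\}$.

These translations preserve $Y$, so they multiply $G$ by constants of
absolute value $1$. Hence $G=\sum_mg_m(w)\mathbf e(m\tau)$, where $m$ runs
over a coset of $\ZZ$ in $\mathbf R$, the $g_m$ are entire, and
$|g_m(w)|\exp(-2\pi m|w|^2)$ is periodic. By Liouville's theorem, $g_m=0$
for $m<0$. Thus $G=\mathbf e(m_0\tau)G_1(q,w)$ with $q=\mathbf e(\tau)$,
where $G_1$ is holomorphic at $q=0$ and $G_1(0,\cdot)\ne0$. By the sub-mean
value inequality, the integral of $\bigl|\log|G_1(q,w)|\bigr|$ over
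$|w|\le c$ is bounded for small $q$. So the integral of $|u|$ over
$|w|\le c$ is $O(\operatorname{Im}\tau)$. This is integrable against
$(\operatorname{Im}\tau)^{-N-1}$, because $N\ge2$.
\end{proof}

\begin{lemma}\label{shell}
Let $\Omega_\eps=\{w\in\BB\mid\eps<\delta_w\le2\eps\}$. Then, locally
uniformly in $z\in\BB$,
$$
\lim_{\eps\to0}\frac1{\vol\Omega_\eps}\int_{\Omega_\eps}
u(w)K(z/|w|,\hat w)\,d\vol(w)=0 .
$$
\end{lemma}
\begin{proof}
The expression is the integral of $u\Phi_\eps$ over a fundamental domain,
where
$$
\Phi_\eps(w)=\frac1{\vol\Omega_\eps}
\sum_{a\in\Gamma w\cap\Omega_\eps}K(z/|a|,\hat a).
$$
We have $\vol\Omega_\eps\asymp\eps^{-N}$ and
$K(z/|a|,\hat a)=K(z,\hat a)+O(\eps)$. So Proposition \ref{equi} gives
$\Phi_\eps(w)\to0$ for each $w$. By equicontinuity this is locally uniform
in $z$.

If $\gamma w\in\Omega_\eps$, then $\gamma^{-1}0$ lies in a hyperbolic ball
about $w$ of volume $O(\eps^{-N})$. The orbit of $0$ is uniformly separated
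and its stabilizer is finite. Hence there are $O(\eps^{-N})$ such $\gamma$,
uniformly in $w$. Thus $\Phi_\eps$ is uniformly bounded, and we conclude by
Lemma \ref{L1} and dominated convergence.
\end{proof}

\subsection{The product formula}

\begin{theorem}\label{prodthm}
Suppose that the divisor $\sum m_HH$ of $F$ consists of finitely many
$\Gamma$-orbits of hyperplanes, each of finite volume modulo its
stabilizer. For $0\in H$, let $b_H$ be any linear form defining $H$. Then
there is a constant $c\ne0$ such that, locally uniformly on $\BB$,
$$
F=c\lim_{\rho\to1}\prod_{|a_H|<\rho}b_H^{m_H}.
$$
\end{theorem}
\begin{proof}
Put $\Lambda=\prod_{0\in H}b_H^{m_H}$ and scale $F$ so that
$(F/\Lambda)(0)=1$. Let $a$ run over the non-zero $a_H$, each repeated
$m_H$ times. We write $\rho^2=1-\eps$. All estimates are for $\eps\to0$,
locally uniformly in $z$.

\emph{Step 1.} Put $S_j(\eps)=\sum_{\delta_a>\eps}\delta_a^jK(z,\hat a)$.
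By Proposition \ref{equi}, this sum has $O(\eps^{-N})$ terms and
$S_0(\eps)=o(\eps^{-N})$. Partial summation gives
\begin{gather}
\sum_a\delta_a^{N+1}<\infty,\qquad
\sum_{\delta_a>\eps}\delta_a^N=O(|\log\eps|),\qquad
S_j(\eps)=o(\eps^{j-N})\quad(j<N),\label{sums}\\
S_N(\eps')-S_N(\eps)=o(1)\quad\text{uniformly for }\eps\le\eps'\le2\eps.
\label{slow}
\end{gather}
Note that $\delta_{a/\rho}=(\delta_a-\eps)/(1-\eps)\le\delta_a$. By
\eqref{sums} and the binomial theorem,
\begin{align*}
S^*(\eps)&:=\sum_{\delta_a>\eps}\delta_{a/\rho}^NK(z/\rho,\hat a)\\
&=\sum_{\delta_a>\eps}(\delta_a-\eps)^NK(z,\hat a)+O(\eps|\log\eps|)
=S_N(\eps)+o(1).
\end{align*}

\emph{Step 2.} Since $\log E(y)=-y^N/N+O(y^{N+1})$, we have
$$
b_a^*(z):=b_a(z)\exp\bigl(\delta_a^NK(z,\hat a)/N\bigr)
=1+O(\delta_a^{N+1})\qquad(|a|\to1).
$$
So $W=\prod_ab_a^*$ converges absolutely. Comparing divisors, we can write
$F=\Lambda We^g$ with $g$ holomorphic on $\BB$ and $g(0)=0$. By dominated
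convergence, $W_\rho(z)=\prod_{|a|<\rho}b^*_{a/\rho}(z/\rho)$ tends to $W$.
The two functions have the same divisor in $|z|<\rho$, so $W_\rho/W\to1$.

Suppose that $\rho$ is none of the numbers $|a|$. Proposition \ref{PJ},
applied to $F(\rho\,\cdot)$, gives
$$
F=\Lambda W_\rho\exp\bigl(-S^*(\eps)/N+I(\eps)\bigr),\qquad
I(\eps)=\int u(\rho\zeta)K(z/\rho,\zeta)\,d\sigma(\zeta).
$$
Here we used that $u-\log|F|^2$ is constant on the sphere of radius $\rho$.
The functions $g$, $S^*$ and $I$ vanish at $z=0$. Therefore
\begin{equation}\label{gformula}
g=-S_N(\eps)/N+I(\eps)+o(1).
\end{equation}

\emph{Step 3.} Substitute $\delta_w$ for $\eps$ in \eqref{gformula} and
average over $w\in\Omega_\eps$. The average of $I$ tends to $0$ by Lemma
\ref{shell}. By \eqref{slow}, we obtain $-S_N(\eps)/N\to g$. Hence
$$
\Lambda\prod_{|a|<\rho}b_a
=\Lambda\prod_{|a|<\rho}b_a^*\cdot\exp(-S_N(\eps)/N)
\longrightarrow\Lambda We^g=F.\qedhere
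$$
\end{proof}

\section{Theta constants and congruence subgroups}

In this section, we prove Theorem \ref{notheta}. Let $\mu=(5,5,5,6,3)/12$
and $\zeta=\mathbf e(1/12)$. The $m_{ij}$ take the values $3,4,6,12$. The
fractional parts of the $5\mu_j$ have sum $1$, so $\Gamma_\mu$ is
arithmetic by \cite[\S12]{DM}. The Prym variety is the part of the Jacobian
of $C$ on which $w\mapsto\zeta w$ acts by primitive $12$-th roots of unity.

\subsection{Three complex reflections}

Put $x_5=\infty$. Let $s_1,s_2,s_3$ be the linear monodromies of the half
twists of $(x_1,x_2)$ and $(x_2,x_3)$ and of the full twist of $(x_3,x_4)$.
Each has eigenvalues $1,1,\zeta$. They generate an irreducible group $G$,
whose projective image is $\Gamma'_\mu$. The action of $G$ on
$\BB^\circ/\Gamma_\mu=M$ permutes $x_1,x_2,x_3$, and gives a surjection
$G\to\mathfrak S_3$.

Write $s_j=1-\alpha_j\otimes f_j$. By irreducibility, the $\alpha_j$ and
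the $f_j$ are bases. Put $a_{jk}=f_j(\alpha_k)$, so that $a_{jj}=1-\zeta$.
The relation $s_1s_3=s_3s_1$ gives $a_{13}=a_{31}=0$. By irreducibility,
$s_2$ and $s_3$ do not commute. Expanding the braid relations
$s_1s_2s_1=s_2s_1s_2$ and $(s_2s_3)^2=(s_3s_2)^2$, we find
$a_{12}a_{21}=-\zeta$ and $a_{23}a_{32}=-2\zeta$. After rescaling the
$\alpha_j$, we have
\begin{equation}\label{cartan}
(a_{jk})=
\begin{pmatrix}1-\zeta&1&0\\-\zeta&1-\zeta&1\\0&-2\zeta&1-\zeta\end{pmatrix},
\qquad\det(a_{jk})=1-\zeta^3 .
\end{equation}
Thus $G\subset GL_3(\ZZ[\zeta])$. For a non-zero ideal $\mathfrak a$, let
$G(\mathfrak a)$ be the kernel of reduction modulo $\mathfrak a$.

\subsection{Congruence quotients}

We use the following part of Mitchell's classification (\cite{Mi}, see also
\cite{Bl}). Consider a finite subgroup of $PGL_3(\overline{\mathbf F}_l)$,
$l$ odd, which preserves no point, line, triangle or conic. Then it has a
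non-abelian simple normal subgroup of index $1$ or $3$, or $l\ne3$ and it
lies in the Hessian group of order $216$, or $l=5$ and it is a group
$A_6.2\subset\operatorname{Aut}A_6$. The groups of the last two kinds have
no element of order $12$.

\begin{proposition}\label{noncong}
The image of every $G(\mathfrak a)$ in $\mathfrak S_3$ contains a
$3$-cycle.
\end{proposition}
\begin{proof}
The image is normal, so otherwise it is trivial. Then $G/G(\mathfrak a)$
surjects onto $\mathfrak S_3$ and has a non-central chief factor of order
$3$. This group is a subdirect product of the groups
$G_{\mathfrak p}=G/G(\mathfrak p^e)$, where
$\mathfrak a=\prod\mathfrak p^e$. By the Jordan--H\"older theorem, some
$G_{\mathfrak p}$ has such a chief factor. Let $l$ be the residue
characteristic of $\mathfrak p$.

Suppose $l=2$. Modulo $\mathfrak p$, the plane spanned by
$\alpha_1,\alpha_2$ is invariant. It contains a fixed vector, because
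$(1-\zeta)^2+\zeta\equiv0$. So $G$ is triangular modulo $\mathfrak p$, and
the commutator subgroup of $G_{\mathfrak p}$ is a $2$-group. Its chief
factors of odd order are therefore central, a contradiction.

Suppose that $l$ is odd. Let $\bar G$ be the image of $G$ in
$PGL_3(\ZZ[\zeta]/\mathfrak p)$. The kernel of $G_{\mathfrak p}\to\bar G$
lies in the product of the scalars and an $l$-group. It is nilpotent, so it
centralizes all chief factors. The action on our chief factor thus gives a
subgroup of index $2$ in $\bar G$.

Modulo $\mathfrak p$, the matrix \eqref{cartan} is non-singular and its
entries next to the diagonal are non-zero. So a non-zero invariant subspace
contains some $\alpha_j$, and then all of them. Hence $\bar G$ is
absolutely irreducible. The order of $\zeta$ modulo $\mathfrak p$ is $4$ if
$l=3$, and $12$ otherwise. An element with eigenvalues $1,1,\zeta$
therefore preserves no smooth conic, and it fixes every vertex of a
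triangle which it preserves. So $\bar G$ preserves no point, line, triangle
or conic. By Mitchell's theorem it has a non-abelian simple normal subgroup
of index $1$ or $3$. It then has no subgroup of index $2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{notheta}]
The rational homology of the Prym variety affords the representation of $G$
on $\mathbf Q(\zeta)^3$, up to complex conjugation. Any two lattices in it
are commensurable, so every congruence subgroup contains some
$G(\mathfrak a)$. No cross-ratio is invariant under the cyclic permutation
of $x_1,x_2,x_3$. The first assertion now follows from Proposition
\ref{noncong}. By the transformation formula \cite{I}, a quotient of theta
polynomials as in the theorem is invariant under a principal congruence
subgroup of the Siegel modular group. It is therefore invariant under some
$G(\mathfrak a)$, and so it is not a cross-ratio.
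\end{proof}

\section{Main Theorem}

\subsection{Products and cross-ratios}

The following statement contains Theorem \ref{main}.

\begin{theorem}\label{general}
Let $r\in R_k$. Assume either \eqref{INT}, or that \eqref{HINT} holds and
$r$ is $\mathfrak S_\mu$-invariant with even entries. Then \eqref{product}
converges locally uniformly to an automorphic form of weight $k$, and
\eqref{thomae} holds for every branch of $v$.
\end{theorem}
\begin{proof}
The function $F=(v_0/\kappa_0)^kP_r$ is locally invariant under $PGL_2$.
So it defines a germ on $\BB^\circ$, which continues along every path by
Theorem \ref{DM}(2). By Theorem \ref{DM}(3), near a general point of a
mirror $H$ every branch is a unit times the $r(H)$-th power of an equation
of $H$. When $m_{ij}\notin\ZZ$, we use here that $r_{ij}$ is even and that
$P_r/(x_j-x_i)^{r_{ij}}$ is symmetric in $x_i,x_j$.

The complement in $\BB$ of an analytic set of codimension two is simply
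connected. Hence $F$ is single valued. It extends holomorphically to $\BB$,
with divisor $\sum r(H)H$. Since $v_0^{-k}F=\kappa_0^{-k}P_r(x)$ has no
monodromy, $F$ is an automorphic form of weight $k$. In particular
$|F|^2(1-|z|^2)^k$ is $\Gamma_\mu$-invariant.

By Theorem \ref{DM}(1) and Theorem \ref{prodthm}, the product converges and
$F=c\,\TT_r$. The quotient of $\TT_r$ by $\prod_{0\in H}b_H^{r(H)}$ has the
value $1$ at the origin. So both $\TT_r(p(x))$ and $F(p(x))$ are monic, by
Lemma \ref{monic}. Therefore $c=1$.
\end{proof}

The vector $\mu$ is a rational point in the relative interior of the
polytope $\{0\le\mu_j\le1,\ \sum\mu_j=2\}$, whose vertices are the sums of
two distinct unit vectors. Hence there is $r$ in some $R_k$ with $r_{ij}>0$
for all $i\ne j$. We may lower $r_{hi},r_{jl}$ by $1$ and raise
$r_{hj},r_{il}$ by $1$ without leaving $R_k$. The quotient of the two
identities \eqref{thomae} gives the following corollary.

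\begin{corollary}
Assume \eqref{INT}. Let $\Psi^\rho_{ij}$ be the product of the
$b_H^{m_{ij}}$ over all $H\in\mathcal H_{ij}$ with $|a_H|<\rho$. For
$h<i<j<l$ and $z=p(x)$,
$$
\frac{(x_i-x_h)(x_l-x_j)}{(x_j-x_h)(x_l-x_i)}
=\lim_{\rho\to1}
\frac{\Psi^\rho_{hi}(z)\Psi^\rho_{jl}(z)}{\Psi^\rho_{hj}(z)\Psi^\rho_{il}(z)}.
$$
\end{corollary}

\subsection{Half-integral weights}

We now assume only \eqref{HINT}. Averaging and scaling the matrix found
above, we fix an $\mathfrak S_\mu$-invariant $r\in R_k$ whose entries off
the diagonal are even and positive. Put
$$
\Delta(v)=v_0^{-k}\TT_r(z)\qquad(v\in\mathcal C).
$$
It vanishes exactly over the mirrors, and
$\Delta(v(x))=\kappa_0^{-k}P_r(x)$. For $\mu=(1/6)^{12}$ we can take for
$P_r$ the discriminant. Then $k=132$, and $r(H)=3$ for every mirror.

Put $x_n=\infty$ and omit the factors containing $x_n$ from $\omega$ and
$P_r$. Let $V$ be the quotient of $\CC^{n-1}$ by translations, and
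$X\subset V$ the set of points with distinct coordinates. The map $v$ is
homogeneous of degree $\mu_n-1\ne0$ on $X$, and $p$ is locally
biholomorphic. So $v$ is locally biholomorphic. On $X\times V$ we define
$$
D=\sum_i\xi_i\frac{\partial}{\partial x_i}
+\sum_{i\ne j}\mu_j\frac{(\xi_i-\xi_j)^2}{x_i-x_j}\frac{\partial}{\partial\xi_i},
\qquad\phi_s(x,\xi)=D^s\log P_r\quad(s\ge1),
$$
where $i,j<n$. Each $\phi_s$ is a form of degree $s$ in $\xi$, with
coefficients rational in $x$.

\begin{lemma}\label{jets}
We have
$\phi_s(x,\xi)=\dfrac{d^s}{d\theta^s}
\log\Delta\bigl(v(x)+\theta\,dv_x(\xi)\bigr)\Big|_{\theta=0}$.
\end{lemma}
\begin{proof}
This is a form of Lauricella's differential equations. Let $x$ depend on
$\theta$, and put $f=\prod_j(t-x_j)^{-\mu_j}$. Then
$$
\ddot f+\frac{\partial}{\partial t}
\Bigl(f\sum_j\frac{\mu_j\dot x_j^2}{t-x_j}\Bigr)
=f\Bigl(\sum_j\frac{\mu_j\ddot x_j}{t-x_j}
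-\sum_{i<j}\frac{\mu_i\mu_j(\dot x_i-\dot x_j)^2}{(t-x_i)(t-x_j)}\Bigr).
$$
Along an integral curve of $D$, all residues of the last bracket vanish, so
the bracket is zero. Thus $\ddot f\,dt$ is exact and $\ddot v=0$. The lemma
follows.
\end{proof}

\begin{lemma}\label{natural}
If the germ of $\Delta$ at $v\in\mathcal C$ extends holomorphically to a
connected open set $O\subset\CC^{N+1}$ containing $v$, then
$O\subset\mathcal C$.
\end{lemma}
\begin{proof}
Otherwise the component of $O\cap\mathcal C$ containing $v$ has a boundary
point $v'\ne0$ in $O$. The boundary of $\mathcal C$ is smooth there. By
Proposition \ref{equi}, each neighborhood of $v'$ meets infinitely many of
the hyperplanes over the mirrors inside $\mathcal C$. The extension
vanishes on all of them, so it is identically zero. This is absurd.
\end{proof}

\begin{proposition}\label{rigid}
Let $x,x'\in X$ and $g\in GL(V)$. If $\phi_s(x',g\xi)=\phi_s(x,\xi)$ for
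all $s$ and $\xi$, then $x$ and $x'$ have the same image in
$M/\mathfrak S_\mu$.
\end{proposition}
\begin{proof}
By Lemma \ref{jets}, there is an affine automorphism $A$ of $\CC^{N+1}$
with $Av(x)=v(x')$ and $\Delta\circ A=c\Delta$ near $v(x)$. Lemma
\ref{natural}, applied for $A$ and $A^{-1}$, gives
$A\mathcal C=\mathcal C$. So $A$ fixes $0$, the only singular point of the
boundary. It preserves the zeros of $\Delta$, and thus induces an
automorphism of $\BB^\circ$.

By Theorem \ref{DM}(2), this lifts to a biholomorphic map of $\tilde M$
which sends a point over $x$ to a point over $x'$. Now $\tilde M$ is the
Teichm\"uller space of the sphere with $n\ge5$ punctures. Each of its
automorphisms is induced by a mapping class, by the theorem of Royden and
Earle--Kra \cite{EK}. Hence $x'$ is obtained from $x$ in $M$ by a
permutation $\pi$, and $A$ conjugates the projective monodromy of a twist
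for $\{i,j\}$ to that of a twist for $\{\pi i,\pi j\}$. Since $N\ge2$, the
eigenvalues give
$$
\mu_{\pi i}+\mu_{\pi j}\equiv\mu_i+\mu_j\pmod\ZZ\qquad(i\ne j).
$$
So the differences $\mu_{\pi i}-\mu_i$ are all $0$, or all $\pm1/2$. In the
second case $n$ is even, and half of the weights are obtained from the
other half by adding $1/2$. The smaller half has sum $1-n/8\le1/4$. Two of
its members then have $1<m_{ij}<4/3$, contrary to \eqref{HINT}. Therefore
$\pi\in\mathfrak S_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}]
1. The $\phi_s$ are invariant under simultaneous scaling of $x$ and $\xi$.
So they lie in a field of transcendence degree $2N+1$. Let $h$ be the least
integer such that $\phi_1,\dots,\phi_h$ are algebraically dependent. Then
$h\le2N+2=2n-4$. Let $Q$ be an irreducible relation between them. Its
derivative in the last variable gives a non-zero function
$Q'=Q_h(\phi_1,\dots,\phi_h)$. Applying $D$ repeatedly to the relation, we
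see that for $s>h$ the product $Q'\phi_s$ is a polynomial in
$\phi_1,\dots,\phi_{s-1}$ with constant coefficients. Hence, if
$Q'(x,\cdot)\ne0$, the hypothesis of Proposition \ref{rigid} for $s\le h$
implies it for all $s$.

Identify $V$ with $\CC^{N+1}$, and consider the morphism
$$
\jmath:(x,g)\longmapsto\bigl(\phi_s(x,g\,\cdot)\bigr)_{s\le h}
$$
on $X\times GL(V)$. We have shown that a rational function $f$ on
$M/\mathfrak S_\mu$ is constant on the general fibers of $\jmath$. So
$f=(f_1/f_2)\circ\jmath$ for polynomials $f_1,f_2$ with
$f_2\circ\jmath\ne0$. Substitute $g=(dv_x)^{-1}g_0$, where the constant
matrix $g_0$ is chosen so that the denominator is non-zero at one point.
By Lemma \ref{jets}, this expresses $f$ rationally by the derivatives of
$\log\Delta$ of orders at most $h$.

2. Put $\Phi_s(x)=(\phi_1(x,\cdot),\dots,\phi_s(x,\cdot))$. We claim that
for each $x$ some $\Phi_s(x)$ is stable under $SL(V)$. Suppose not. By the
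Hilbert--Mumford criterion, for every $s$ there are unitary coordinates
$\xi$ and a real unit vector $\lambda$ with sum zero such that only
monomials $\xi^\alpha$ with $\lambda\cdot\alpha\ge0$ occur in $\Phi_s(x)$.
By compactness, one choice serves for all $s$. By Lemma \ref{jets}, only
such monomials occur in the Taylor series of $\Delta(v(x)+dv_x(\xi))$. Its
domain of convergence is then stable under
$\xi_j\mapsto\theta^{\lambda_j}\xi_j$ for $0<\theta\le1$. Some $\lambda_j$
is negative, so this domain contains a whole coordinate axis. This
contradicts Lemma \ref{natural}, because $\mathcal C$ contains no affine
line.

The sets of $x$ with $\Phi_s(x)$ stable are Zariski open and increase with
$s$. So they equal $X$ for large $s$. For such $s$, let $I$ run over a
basis of the polynomials satisfying $I(\Phi\circ g)=(\det g)^qI(\Phi)$. If
$q$ is sufficiently divisible, the $I$ have no common stable zero, and
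their ratios separate the $GL(V)$-orbits of stable points. Thus the set
$Z_s$ of pairs $(x,x')$ with equivalent $\Phi_s(x)$ and $\Phi_s(x')$ is
Zariski closed. The $Z_s$ decrease, and we fix $s$ so large that they have
become stationary.

For $(x,x')\in Z_s$, the sets of those $g$ which realize the equivalence at
the orders $s,s+1,\dots$ are non-empty, Zariski closed and decreasing. So
they have a common element. By Proposition \ref{rigid}, $x$ and $x'$ have
the same image in $M/\mathfrak S_\mu$.

Finally put
$$
\mathcal R_I=\Delta^{q(N+1)}\,
I(\partial\log\Delta,\dots,\partial^s\log\Delta),
$$
where $\partial^j$ is the $j$-th differential in the variables $v$. Each
term of $I$ has total order $q(N+1)$, so $\mathcal R_I$ is a polynomial in
$\Delta$ and its derivatives. The $\mathcal R_I$ are homogeneous of one
degree, and they transform by $\det^{-q}$ under the linear monodromy over
$M/\mathfrak S_\mu$. By Lemma \ref{jets}, the projective points
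$(\mathcal R_I(v(x)))_I$ and $(I(\Phi_s(x)))_I$ coincide. Hence these forms
have the required property.
\end{proof}

\end{document}
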